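\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\lat}[1]{\langle #1\rangle}

\begin{document}

\title{Severi varieties of toric surfaces with assigned boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the irreducible components of the variety of curves of given genus on an arbitrary polarized toric surface that pass through general assigned points of the toric boundary.
\end{abstract}
\maketitle

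\section{Introduction}

We study the irreducibility problem for Severi varieties on toric surfaces when some, or all, of the points at which the curves meet the toric boundary are assigned in advance. The ground field is $\CC$.

Without assigned points, irreducibility was proved by Harris \cite{Har86} for the plane, by Tyomkin \cite{Tyo07} for Hirzebruch surfaces and for rational curves, and by Christ, He and Tyomkin \cite{CHT22,CHT25} for a large class of $h$-transverse polygons. In \cite{Tyo14}, Tyomkin found a toric Severi variety of genus one with two components. Lang and Tyomkin \cite{LT23} attached to every component a sublattice and, for certain polygons called kites, a signature. They deduced lower bounds for the number of components, and proved them sharp for kites in genus one. They left open the exact number, and the question whether every component degenerates to curves of smaller genus.

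Assigned points appear in the work of Caporaso and Harris \cite{CH98}. When all boundary points are assigned, one obtains the genus strata in the base of the Goncharov--Kenyon integrable system \cite{GK13}. The stratum of genus zero is finite, and its points are counted in \cite{GHZ}. Our goal is to find the components in every positive-dimensional case: for every polygon, every genus, and any number of general assigned points.

The proof has two parts. In the first we classify the components when no point is assigned. Using the wall-crossing principle of \cite{CHT23,CHT25}, we show that every component contains curves whose tropicalization is dual to a triangulation with $g$ inner vertices. Such curves were used in \cite{LT23} to construct components. We then move the inner vertices one at a time, each move following a family of elliptic curves with level structure as in \cite{Tyo14}. In the second part we study the map that sends a curve to its boundary points. We prove that its Stein factorization is an isogeny of tori, and compute this isogeny from the triangulations.

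\section{The classification}

Let $M=\ZZ^2$, let $\Delta$ be a two-dimensional lattice polygon with a vertex at the origin, and let $(X,\CL)$ be the corresponding polarized toric surface. Set
$$B:=\partial\Delta\cap M,\qquad I:=\Delta^\circ\cap M,\qquad n:=|B|.$$
For $A\subset M$, let $\lat A$ be the lattice generated by the differences of points of $A$.

A general curve in $|\CL|$ meets the boundary in $n$ points, and any $n-1$ of them determine the last one. Choose a set $q$ of $k\le n-1$ points on the one-dimensional orbits, the number of points on each orbit being at most the integral length of the dual side. Let $V_g(q)\subset|\CL|$ be the variety of integral curves of geometric genus $g$ that contain $q$ and avoid the zero-dimensional orbits.

Call a lattice $L$ with $\lat B\subseteq L\subseteq M$ \emph{admissible} if $\delta_L:=|I\cap L|-g\ge0$; for $g=0$ we also require $L=\lat B$. We say that $\Delta$ is a \emph{kite for $L$} if, in some affine coordinates on $L$,
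\begin{equation}\label{eq:kite}
\Delta=\conv\{(0,0),(\pm1,j),(0,h)\},\qquad 0\le j\le h.
\end{equation}
In this case $n=4$. We call the two boundary points dual to the segments at $(0,0)$ \emph{lower}, and the other two \emph{upper}.

If $\Delta$ is not a kite for $L$, set $c_L:=1$. Otherwise consider the integers $\kappa$ with
\begin{equation}\label{eq:kappa}
|\kappa|\le\min\{g,\delta_L\},\qquad \kappa\equiv\delta_L \pmod 2 .
\end{equation}
Let $c_L$ be their number if $q$ contains two lower points or two upper points, and their number up to sign if it does not.

\begin{theorem}\label{thm:main}
Let $g\ge0$, let $k\le\min\{n-1,\,n+g-2\}$, and let $q$ be general. Then $V_g(q)$ is equidimensional of dimension $n+g-1-k$, and it has exactly
$$\sum_{L\ \mathrm{admissible}}c_L\,[M:L]^{\max\{k-1,0\}}$$
irreducible components. The general curve of each component is nodal, and the closure of each component contains irreducible rational nodal curves.
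\end{theorem}

In particular, if $X$ is smooth and $1\le g\le |I|$, then the curves of genus $g$ with a given general intersection with the boundary form an irreducible variety of dimension $g$.

\section{Proof of Theorem~\ref{thm:main}}

Lengths, heights and areas are lattice-normalized. We often use the fact that a lattice polygon with an interior lattice point has one at height one over any given side.

\subsection{Components and their lattices}\label{sec:lat}
Let $\TT\subset X$ be the torus. We identify $H_1(\TT,\ZZ)$ with $M$ by means of the determinant. Let $\nu_1,\dots,\nu_n$ be the primitive vectors that make up $\partial\Delta$. Let $Y_g\subset\CM_{g,n}$ be the locus where $\sum\det(\nu_i,m)p_i$ is principal for all $m\in M$. A point of $Y_g$ gives a map $f\colon C^\circ:=C\setminus\{p_i\}\to\TT$, unique up to translation. We put
$$\chi:=f_*\colon H_1(C^\circ,\ZZ)\to M.$$

The variety $V_g(\emptyset)$ has pure dimension $n+g-1$, and its general curves are nodal and transverse to the boundary; see \cite{KS13}, \cite[Theorem~2.8]{Tyo07} and \cite[\S2.2]{LT23}. Its components therefore come from those components of $Y_g$ on which the points $f(p_i)$ are generically distinct. From now on a \emph{component} $V$ is one of these; it has dimension $n+g-3$. Following \cite{LT23}, let $L(V)\supseteq\lat B$ be the image of $\chi$. We call $V$ \emph{primitive} if $L(V)=M$. Lifting $f$ to the covering of $\TT$ defined by $L$ identifies the components with lattice $L$ with the primitive components for the pair $(\Delta,L)$.

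\begin{proposition}\label{prop:free}
Let $g\ge1$. There are no components if $g>|I|$. If $g\le|I|$ and $\Delta$ is not a kite for $M$, there is exactly one primitive component. If it is a kite, there is exactly one for each $\kappa\ge0$ satisfying \eqref{eq:kappa}.
\end{proposition}

The proof ends in \S\ref{sec:kites}. We start with genus one, where we allow arbitrary non-zero vectors $\nu_1,\dots,\nu_d$ with sum zero that generate a lattice $M_1$ of rank two. On $\CC/(\ZZ+\tau\ZZ)$, Abel's theorem reads $\sum\nu_i\otimes p_i=\pm(\chi(\alpha)\tau-\chi(\beta))$, where $\alpha,\beta$ are the standard cycles. This equation is affine in the $p_i$. Hence a component $W\subset\CM_{1,d}$ of the solution set has dimension $d-2$, and is determined by the $SL_2(\ZZ)$-orbit of the pair $(\chi(\alpha),\chi(\beta))$ in $M/M_1$. Such an orbit is in turn determined by the subgroup $A$ that the pair generates and by the element $\chi(\alpha)\wedge\chi(\beta)$ of $\bigwedge^2A$. Consequently,
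\begin{equation}\label{eq:cusps}
\text{$a\in A$ is the first entry of a pair in the orbit if and only if $A/\ZZ a$ is cyclic.}
\end{equation}
Since $M/\lat B$ is cyclic, a component of $Y_1$ is determined by its lattice.

\subsection{Local equations at the boundary}
Let $z\in\overline\CM_{g,n}$ have dual graph $G$ and smoothing parameters $t_e$. On a branch of $Y_g$ at $z$, the vanishing cycle $\gamma_e$ has a \emph{slope} $\nu_e:=\chi(\gamma_e)$. When we say that $V$ \emph{passes through} $z$, the slopes are part of the data. The \emph{cone} $\sigma$ of $z$ consists of the positive lengths $l_e$ with $\sum_{e\in c}\pm l_e\nu_e=0$ for every cycle $c$ of $G$. It parameterizes plane tropical curves up to translation, and it is non-empty if $V$ passes through $z$.

Let $\omega$ be the $M\otimes\CC$-valued differential with simple poles at the $p_i$ whose periods are given by $2\pi i\chi$ around the $p_i$, on the $\gamma_e$, and on the $A$-cycles of the components of $z$. It extends holomorphically to the boundary. The branch satisfies the equations saying that the remaining $g$ periods are also given by $2\pi i\chi$. By the standard asymptotics of periods \cite[Chapter~III]{Fay73}, the equation of a $B$-cycle of a component is holomorphic, while that of a cycle $c$ of $G$ is
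\begin{equation}\label{eq:log}
\sum_{e\in c}\pm\nu_e\log t_e=2\pi i\chi(c)+(\text{a holomorphic function}).
\end{equation}
Taking linear combinations, we split the $2g$ scalar equations into equations with independent logarithmic parts and holomorphic equations. We call the latter \emph{residual}. Once we shall meet a residual equation $u_1t_{e_1}=u_2t_{e_2}$ with units $u_i$. We count it among the logarithmic equations, and add the condition $l_{e_1}=l_{e_2}$ to the definition of $\sigma$.

We call $z$ \emph{regular} if the residual equations, restricted to the stratum of $z$, have independent differentials at $z$. Then, after multiplying the $t_e$ by units, a branch becomes the product of a smooth germ and a coset of the subtorus spanned by $\sigma$. The orbit structure of its closure gives the following.

\begin{lemma}\label{lem:face}
Let $V$ pass through a regular point $z$, and let $\sigma'$ be a face of its cone. Smooth the nodes whose lengths vanish on $\sigma'$. Then $\overline V$ meets the resulting stratum in a variety of dimension $n+g-3-\dim\sigma'$ whose closure contains $z$.
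\end{lemma}

Suppose for example that $G$ is trivalent, has no residual equations, and that a single edge vanishes on a facet $\sigma'$. Then $\overline V$ contains the whole stratum $\CM_{0,4}$. So $V$ passes through all three resolutions of the four-valent vertex, and these again have no residual equations. We call this \emph{wall-crossing}; cf.\ \cite{CHT23,CHT25}.

\subsection{Triangulations}
Let $S\subseteq I$ have $g$ elements, and take a regular triangulation of $\Delta$ with vertex set $B\cup S$. Its dual graph defines a point $z$ with no residual equations; the edge dual to $[x,y]$ has slope $\pm(x-y)$. A nearby curve $C^\circ$ is a union of pairs of pants. A choice of seams cuts it into two copies of the thickened graph, and provides a closed curve $\beta_s$ around the face of each $s\in S$. Put $\varphi(s):=\chi(\beta_s)$.

By \eqref{eq:log}, every $\varphi\in M^S$ defines exactly one branch at $z$. Parallel legs of the tropical curve are distinct, so this branch lies in a component $V$, and
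$$L(V)=\lat{B\cup S}+\textstyle\sum_s\ZZ\varphi(s).$$
Let $\Phi(V,S)$ be the set of those $\varphi$ whose branch lies in $V$. We say that $V$ \emph{contains} $S$ if this set is non-empty.

Any two regular triangulations with vertex set $B\cup S$ are connected by flips. A flip is a wall-crossing that can be performed along a real arc of $\CM_{0,4}$, and then it preserves the seams. Thus $\Phi(V,S)$ does not depend on the triangulation. Whether $V$ contains $S$ does not depend on the labelling of parallel legs either, since two neighbouring ones can be exchanged by a wall-crossing.

Say that $x,y\in B\cup S$ \emph{see} each other if no other point of $B\cup S$ lies between them. Then $[x,y]$ is an edge of some regular triangulation. Changing the seams by the Dehn twist at this edge shows that
\begin{equation}\label{eq:twist}
\Phi(V,S)\ \text{ is invariant under translation by }\ (x-y)(\delta_x-\delta_y).
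\end{equation}
Here $\delta_x$ is the characteristic function of $x$ on $S$, which is zero for $x\in B$.

\begin{lemma}\label{lem:planar}
Every component contains some set $S$.
\end{lemma}

\begin{proof}
Consider connected graphs of genus $g'$ with legs $\nu_i$, with non-empty cone, and with non-zero slopes that span the plane at each vertex. By \cite[Propositions~3.7 and~3.9]{GM07} there are finitely many of them, and the dimension of the cone is as follows. It is $n+g'-3$ for a trivalent graph. It is $n+g'-4$ if the graph is trivalent except for one four-valent vertex, or except for two four-valent vertices joined by two edges. Otherwise it is smaller.

Call a trivalent graph of this kind \emph{good} if $V$ passes through it. Good graphs exist, because a curve through $n+g-1$ tropically general points has a simple tropicalization \cite[\S4]{Mik05}. Given a good graph, glue the triangles dual to its vertices into a flat surface $\Sigma$ with boundary. Call a vertex of $\Sigma$ \emph{bad} if it is interior with angle greater than $2\pi$, or on the boundary with angle greater than $\pi$. Suppose there is no bad vertex. By Gauss--Bonnet, and because the $\nu_i$ are not all parallel, $\Sigma$ is a flat disc with convex boundary. So $\Sigma=\Delta$, and we are done.

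Otherwise, among the good graphs with $\Sigma$ of maximal area, choose one together with a bad vertex $w$ minimizing $\int_\Sigma F$. Here $F$ is affine on the triangles, equals $1$ at $w$, and vanishes at the other vertices. The function $F$ is strictly concave across some edge. Indeed, a locally convex function on an angle greater than $\pi$ with a maximum at the apex is constant, and then $w$ would be the only vertex of $\Sigma$.

The jumps of the gradient of $F$ across the edges form a vector in the span of $\sigma$. Move from a general point of $\sigma$ in this direction until a facet is reached. By the dimension statement, one of three things happens there: a triangular cycle shrinks to a point, a trapezoidal cycle is flattened, or a single edge $e$ vanishes. In the first two cases the cycle surrounds a vertex of angle $2\pi$. There $F$ attains its minimum, so the lengths in question do not decrease. Hence a single edge $e$ vanishes, and $F$ is concave across it. Consider the quadrilateral with diagonal $e$.

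If it is strictly convex, the flip keeps $\Sigma$ and decreases $\int F$. If it has an angle greater than $\pi$, wall-crossing replaces it by the convex polygon with the same four sides, which has larger area. Both contradict our choice.

Finally, let it have an angle $\pi$. This angle is at $w$, since $F$ is concave across $e$. Two edges $e_1,e_2$ leave the four-valent vertex in the same direction. They are not both legs, since $w$ is bad. At a general point of the facet they end at different distances. Otherwise, merging them would give a graph with a five-valent vertex and a cone of dimension $n+g-4$. Let $e_1$ end first, at a vertex $v$. Pass to the resolution in which $e_1$ and $e_2$ split off a common edge, and slide the splitting point up to $v$. This gives a four-valent vertex dual to a trapezoid, which is larger than the triangle dual to $v$. One more wall-crossing gives a good graph of larger area, a contradiction.
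\end{proof}

\subsection{Moving one point}
Let $T\subset I$ have $g-1$ elements. The points of $B\cup T$ are \emph{marked}, and those of $I\setminus T$ are \emph{holes}. A \emph{cell} is a closed convex polygon $P$ with marked vertices and no marked interior point. Let $\lat P$ be the lattice generated by the differences of its marked points, and let $\lat{P,s}$ be the same with $s$ added. An \emph{empty triangle} is a cell with only three marked points. For a hole $s\in P$ and $\varphi\in\Phi(V,T\cup s)$, put
$$\Lambda:=\lat{P,s}+\ZZ\varphi(s).$$
We also regard $\Lambda$ as an affine lattice through $s$.

\begin{lemma}\label{lem:move}
Assume that $P$ is an empty triangle, or that its interior meets $\Lambda$. Let $s'\in P\cap\Lambda$ be a hole such that $\Lambda/\lat{P,s'}$ is cyclic.
\begin{enumerate}
\item[(a)] There is $\varphi'\in\Phi(V,T\cup s')$ giving the same lattice $\Lambda$.
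\item[(b)] Let $\psi\in M^T$ vanish at the marked points of $P$ other than its vertices. Then $\varphi+\psi\in\Phi(V,T\cup s)$ if and only if $\varphi'+\psi\in\Phi(V,T\cup s')$.
\end{enumerate}
\end{lemma}

In this situation we say that we \emph{move} $s$ to $s'$.

\begin{proof}
Let $P$ have $d$ marked points. Take a regular subdivision $\CP$ of $\Delta$ into $P$ and triangles, in which all other marked points are vertices. Consider the stratum with a component of genus one for $P$, a rational component for each triangle, and a node for each interior segment between consecutive marked points of an edge. Its cone has dimension $n+g-1-d$.

If a side of $P$ consists of several segments, the residual equations say that the monomial along this side takes proportional values at the corresponding nodes of the two components. These \emph{matching equations} determine the outer component up to finitely many choices. Hence a subvariety of $\overline V$ of dimension $d-2$ in this stratum dominates one of the components $W\subset\CM_{1,d}$ of \S\ref{sec:lat}. We show how to pass from $s$ to such a $W$ with $A=\Lambda/\lat P$, and from $W$ to $s'$. By \eqref{eq:cusps}, the pair defining $W$ can be chosen with first entry $s'$.

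\emph{Interior points.} If $s$ is interior to $P$, refine $\CP$ to a triangulation and apply Lemma~\ref{lem:face}. If $s'$ is interior, then $W$ contains an arc tending to the point given by the star triangulation of $P$ at $s'$, with general lengths. Lift this arc to $\overline V$. By the matching equations, each outer triangle is subdivided by the segments from its apex to the marked points of its base. So the limit is dual to a triangulation with vertex set $B\cup T\cup s'$.

\emph{Points on a side over which $P$ has height at least two in $\Lambda$.} Let $s$ be such a point. Apply Lemma~\ref{lem:face} to reach the stratum in which $P$ carries a rational component and $s$ is treated as marked. There $\overline V$ dominates $\CM_{0,d+1}$. Place the two nodes $e_1,e_2$ adjacent to $s$ at $0$ and $\infty$, and let $z_i$ be the other special points, with slopes $\nu_i$. If $\eta$ is the height over the side, the matching equation for $e_1,e_2$ reads, up to signs,
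$$\eta_1\log(\zeta_1/\zeta_2)=\textstyle\sum\eta(\nu_i)\log z_i+2\pi i\,\eta(\varphi(s)).$$
Here $\eta_1$ is the height of the outer triangle, and $\zeta_1,\zeta_2$ are the positions of the nodes on its component. The right-hand side vanishes on a hyperplane. By the height assumption, this hyperplane does not lie in a diagonal $z_i=z_j$.

Go to a general point of the hyperplane. There $\zeta_1$ and $\zeta_2$ collide, and a bubble appears, attached by a new node $\gamma$. This point is regular: the displayed equation is solved for a $z_i$, and the other matching equations for outer coordinates. The face $l_{e_1}=l_{e_2}=0$ of its cone leads to the stratum of genus one. The image of $\chi$ on the new component is $\Lambda$.

For $s'$ we run this path backwards, using the face $l_\gamma=0$. In both directions we need that no other pair of nodes on a side has equal values of the monomial at a general point of the hyperplane. If it did, then the map sending a rational curve to its boundary points would have positive-dimensional fibres on the hyperplane. Rational curves with fixed boundary points are rigid, so the maps would be multiple covers. Covers of degree $m$ of curves with $d'$ punctures have codimension at least $(m-1)(d'-2)$, by Riemann--Hurwitz. Thus $m=2$ and $d'=3$, and $P$ is twice a unimodular triangle of $\Lambda$ with a marked midpoint. This is excluded by our hypothesis.

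\emph{Height one.} Here $P$ is an empty triangle, and $s,s'$ lie on the same side. The nodes $e_1,e_2$ now collide on both components at once, creating nodes $\gamma_1,\gamma_2$. The residual equation is the vanishing of a period of $\eta(\omega)$ on the part of genus one between them. It holds identically when $t_{\gamma_1}=t_{\gamma_2}=0$. By \cite[Chapter~III]{Fay73}, its derivative in $t_{\gamma_i}$ is, up to a constant, the product of two values at the node: that of $\eta(\omega)$ on the outer branch, and that of the regular differential on the inner branch. Both are non-zero. So the equation is $u_1t_{\gamma_1}=u_2t_{\gamma_2}$, which is Speyer's well-spacedness condition \cite{Spe14}, and the point is regular.

The face $l_{e_1}=l_{e_2}=0$ leads to the modular curve $W\subset\CM_{1,2}$ on which the difference of the two points has order $[\Lambda:\lat P]$. This curve has a cusp corresponding to $s'$, and from there we return in the same way. This proves (a).

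The equations of the strata just used involve $\varphi$ only through its values at $s$ and at the marked non-vertices of $P$. So the branch $\varphi+\psi$ can be carried along the same path. The two homomorphisms $\chi$ differ by $c\mapsto\sum_t(\alpha_t\cdot c)\psi(t)$. Here $\alpha_t$ is the sum of the vanishing cycles along a path of segments of $\CP$ from $B$ to $t$ that avoids $s$ and $s'$. These nodes persist throughout, so at the end the difference is again $\psi$. This proves (b).
\end{proof}

\begin{lemma}\label{lem:hidden}
Let $u\in S$ be the only point of $B\cup S$ between $x,y\in B\cup S$, and let $e$ generate $\lat{x,u,y}$. Then $\Phi(V,S)$ is invariant under $2e(\delta_x-\delta_y)$.
\end{lemma}

\begin{proof}
Write $y-x=Ne$ and $\psi:=e(\delta_x-\delta_y)$. If $u=x+ae$, then \eqref{eq:twist} gives invariance under $\operatorname{lcm}(a,N-a)\psi$. By Lemma~\ref{lem:move}(b), we may first move $u$ within an empty triangle with side $[x,y]$. The value $a=1$ gives $(N-1)\psi$, which suffices if $N\le3$. Let $N\ge4$. If the triangle has height one in $\Lambda$, we can also take $a=2$, and $\gcd(N-1,2(N-2))$ divides $2$. Otherwise we move $u$ to an interior point of height one in $\Lambda$. Then $x$ sees $y$, which gives $N\psi$.
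\end{proof}

\subsection{Lowering the genus}
Let $V'$ be a component of genus $g-1$. Write $V'\prec V$ if $\overline V$ contains a divisor of irreducible curves with one node, of slope zero, whose normalizations are dense in $V'$. The curves in $|\CL|$ given by $V'$ are then limits of those given by $V$.

\begin{lemma}\label{lem:drop}
\begin{enumerate}
\item[(a)] If $V$ contains $T\cup s$, then some $V'\prec V$ contains $T$.
\item[(b)] If $V'\prec V$ contains $T$, then $V$ contains a set $T\cup s$ with $L(V)=L(V')+\ZZ s$.
\item[(c)] If $V$ is primitive of genus $g\ge1$, there is a chain $V_1\prec\dots\prec V_g=V$ of primitive components.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a regular triangulation with vertex set $B\cup T$, and a triangle $P\ni s$. If $\Lambda/\lat P$ is not cyclic, then no side of $P$ is primitive in $\Lambda$. We can then move $s$ to the first point of $\Lambda$ on any side, and regard it as a point of the adjacent triangle. The boundary segments are primitive, so eventually we reach a triangle with $\Lambda/\lat P$ cyclic.

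By \eqref{eq:cusps} with $a=0$, the curve $W$ has a cusp at which the component of genus one becomes an irreducible nodal curve, with slope zero at the node. The same holds in the case of height one. This point is regular, since the torsion conditions on $\CC^*$ are \'etale. The length of the loop is a free coordinate on its cone. Lemma~\ref{lem:face}, applied to the corresponding ray, gives the required divisor.

(b) Degenerate the curves of $V'$ to a triangulation with vertex set $B\cup T$, and follow the two points that are glued. They have the same image under $f$, and the tropical curve is embedded. So they tend to the same vertex, or to the same point of an edge. The limit maps are immersions, also at the punctures. Hence the two points stay distinct and do not run into a leg. The limit is therefore one of the cusps considered in (a). By Lemma~\ref{lem:face}, $\overline V$ contains the curve $W$ through it. We leave $W$ at the cusp $s\equiv\pm\chi(\alpha)$, where $\alpha$ meets the vanishing cycle of the node once.

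(c) Chains exist by (a). Choose one with $L:=L(V_1)$ maximal, and suppose $L\ne M$. Let $t\in I\cap L$ have height one in $L$ over a side, so that $\lat{B\cup t}=L$. Then $V_1$ contains $\{t\}$ by \S\ref{sec:lat}. By (b), some $V_i$ contains a set including $t$ and a point $s\notin L$. By (a), a component of genus two below $V$ contains $\{t,s\}$. The point $s$ lies in a triangle spanned by $t$ and a primitive boundary segment. Move it to the point $s'$ of height one in $\Lambda$ over this segment. Then $\lat{B\cup s'}$ contains $t$ and $s$. Removing $t$ by (a) contradicts the maximality of $L$.
\end{proof}

By (a) and Lemma~\ref{lem:planar}, the closure in $|\CL|$ of every component contains the irreducible family of rational curves.

\subsection{Polygons that are not kites}\label{sec:nonkite}
Assume that $\Delta$ is not a kite for $M$. Since $M/\lat B$ is cyclic, every non-empty $S\subseteq I$ is contained in some primitive component. We prove uniqueness by induction on $g$; the case $g=1$ is known. Let $V$ be primitive of genus $g\ge2$. By induction and Lemma~\ref{lem:drop},
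\begin{equation}\label{eq:ext}
\text{for every $T\subset I$ with $|T|=g-1$, the component $V$ contains some $T\cup s$.}
\end{equation}

Put $\Delta_0:=\Delta$. As long as $\Delta_i$ has interior lattice points, choose a vertex $v$ of it and let $\Delta_{i+1}:=\conv((\Delta_i\cap M)\setminus v)$. Let $u_0,\dots,u_{r+1}$ be the lattice points on the part of $\partial\Delta_{i+1}$ facing $v$. We call $u_1,\dots,u_r$ the \emph{sail} at $v$. The triangles $vu_ju_{j+1}$ are unimodular.

Listing the successive sails orders the set $I$. Let $T$ consist of the first $g-1$ points, and let the last of them be $t=u_j$, on the sail at the vertex $v$ of $\Delta_i$. Put $b:=u_{j-1}$ and $c:=u_{r+1}$. Every hole lies in one of the cells
$$\tau:=\conv\{v,t,c\},\qquad Q:=\conv\big(((\partial\Delta_i\cap M)\setminus v)\cup\{u_1,\dots,u_j\}\big).$$
If $Q$ has interior lattice points, let $s_0$ be one of height one over $[b,t]$. Otherwise let $s_0:=u_{j+1}$. Each point of $T\cup s_0$ forms a unimodular triangle with two points that are in $B$ or come earlier. So the vectors \eqref{eq:twist} generate $M^{T\cup s_0}$, and only one component contains $T\cup s_0$. It remains to show that $V$ does.

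For $P=\tau$ or $Q$, let $\Lambda_P$ be maximal among the lattices $\Lambda$ that occur for $V$ and holes of $P$, if any do. The group $M/\lat P$ is cyclic. Hence, when Lemma~\ref{lem:move} applies, every hole $s\in P\cap\Lambda_P$ occurs, and $\psi(s)\in\Lambda_P$ for every $\psi$ that preserves $\Phi(V,T\cup s)$. In particular, all marked points seen from $s$ lie in $\Lambda_P$. Choose coordinates with
$$t=(0,0),\quad v=(-1,0),\quad b=(0,-1),\quad c=(x,y),\qquad x\ge0,\ y\ge1.$$
We shall use the following fact.
\begin{equation}\label{eq:int}
\text{For integers $D\ge2$ and $H>D+1$, there is an integer in $\big[\tfrac HD,\tfrac{2H}{D+1}\big)$.}
\end{equation}
Indeed, $2$ works if $H\le2D$, and $3$ works if $(D,H)=(2,5)$. Otherwise the interval has length at least one.

\smallskip
\emph{Step 1. If a hole of $\tau$ occurs and $x\ge2$, then $\Lambda_\tau=M$.}
We have $\Lambda_\tau=\ZZ\times m\ZZ$ for some $m$. If it contains a hole on the line $bt$, then $y/m>x+1$, and \eqref{eq:int} gives a hole of $\tau\cap\Lambda_\tau$ with first coordinate $1$. So there is always such a hole off that line. It sees $v$, $t$ and $b$, whence $m=1$.

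\smallskip
\emph{Step 2. Suppose that a hole of $P$ occurs, where either $P=Q$ and $Q^\circ\cap M\neq\emptyset$, or $P=\tau$, $x\le1$ and $Q^\circ\cap M=\emptyset$. Then $\Lambda_P=M$.}
Put $a:=v$ in the first case and $a:=b$ in the second. Suppose that $\Lambda:=\Lambda_P\ne M$. Then $a\notin\Lambda$, so no hole of $P\cap\Lambda$ sees $a$. Let $s$ be such a hole. It is hidden from $a$ by a point $u\in T\cap\partial P$, and $e:=u-a$ is primitive. Let $\xi\ge0$ be the distance from the line $au$. The cell $P$ has a marked point $z_1$ with $\xi(z_1)=1$. By Lemma~\ref{lem:hidden}, $2e\in\Lambda$, so $\Lambda$ has index two.

We claim that no marked point $z_2$ has $\xi(z_2)=2$. If $z_2\notin\Lambda$, then $z_2-s$ is primitive and $s$ sees $z_2$, which is impossible. If $z_2\in\Lambda$, move $u$ along the line to $u':=s-e$. This point sees $z_1$ and $z_2$, and a combination of $z_1-u'$ and $z_2-u'$ is an odd multiple of $e$. So a combination of the vectors \eqref{eq:twist} vanishes at $u'$ and is an odd multiple of $e$ at $s$. By Lemma~\ref{lem:move}(b) we get $e\in\Lambda$, a contradiction.

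Next, all holes lie on the line $au$. This is clear for $P=\tau$. For $P=Q$, suppose that a vertex $z$ of $Q$ has $\xi(z)\ge2$. The triangle $usz$ contains a point of $\Lambda$ with $\xi=1$. That point sees $v$, so it is not a hole, and hence $[u,z]$ lies in a side of $Q$. The lattice point of $[u,z]$ with $\xi=2$ belongs to $\Lambda$ and is not marked. So it is a hole on $[t,c]$, and it sees $v$, a contradiction. Thus $\xi\le1$ on $\Delta_i$, as required.

It follows that $\Delta$ has no lattice point with $\xi=2$. Since $[a,s]$ has length at least three, we get $\xi\le1$ on $\Delta$. The lattice points with $\xi=1$ are seen from $s$, so they lie in $\Lambda$. There is thus exactly one on each side of the line, and the two are congruent modulo $2M$. So $\Delta$ is a kite, contrary to our assumption.

\smallskip
\emph{Step 3. If $Q^\circ\cap M\ne\emptyset$, then a hole of $Q$ occurs.}
By \eqref{eq:ext}, we may assume that $V$ contains $T\cup s$ with $s\in\tau\setminus Q$. Then $x\ge1$.

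Let $x=1$. Then $t\in[b,s]$ lies in the cell $\conv(Q\cup s)$ and sees $v$. So we can move $t$ to an interior point $p$ of $Q$ of height one over $[b,c]$. Now $s$ sees the unimodular triangle $bcp$, and can be moved within the triangle $vbc$ to the former position of $t$.

Let $x\ge2$. By Step~1, $s$ can be moved to any hole of $\tau$, so we may assume that $[t,c]$ is primitive. As $[v,c]$ is primitive, $y\ne x+1$. Three cases remain.

\emph{Case $y\ge x+2$.} The triangle $btc$ contains a hole $p=(p_1,p_2)$ with $p_2>p_1>0$. For $y>2x$ take $(1,\lfloor y/x\rfloor)$. For $y=2x-1$ take $(2,3)$. For $y<2x-1$ take $(m,m+1)$, with $m$ given by \eqref{eq:int} for $D=y-x$ and $H=x$. The chosen point lies on $[b,c]$ only if $btc$ has no interior lattice point. In that case $[b,c]$ is not a side of $Q$, so $p$ is still a hole. Move $s$ to $(0,1)$, and then move $t$ to $p$ within the triangle $bsc$. Before the last move, the vectors \eqref{eq:twist} for the pairs among $v,b,t,s$ allow us to change $\varphi(s)$ arbitrarily while fixing $\varphi(t)$. By Lemma~\ref{lem:move}(b), we may thus assume afterwards that $\varphi(s)=(1,0)$. Hence $s$ can be moved to $(0,0)$ within the triangle $vbp$.

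\emph{Case $x\ge y+2$.} Move $s$ to a hole $(s_1,s_2)$ of $\tau$ with $s_1>s_2$. For $x>2y$ take $(\lfloor x/y\rfloor,1)$. Otherwise take $(m+1,m)$, with $m$ given by \eqref{eq:int} for $D=x-y$ and $H=y$; here $H>D+1$ because $(1,1)$ is interior to $\tau$. Move $t$ to $p:=(1,0)\in Q$ within the triangle $vbs$. Then, as before, move $s$ to $(0,0)$ within the triangle $vpc$.

\emph{Case $x=y+1$.} Now $[b,c]$ has length $y\ge3$ and is a diagonal of $Q$. The point $v$ has height two over it. The point $t$ and the holes of $\tau$ have height one.

Suppose first that $j\ge2$. Put $p:=(1,0)\in[b,c]$ and apply \eqref{eq:ext} to $(T\setminus t)\cup p$, obtaining a new point $s$. If $s$ is interior to $vbc$, it forms a unimodular triangle with $b$ and $p$, and can be moved to $t$ within $vpc$. Otherwise $s\in Q$. The point $u_{j-2}$ has odd height over $[b,c]$, since $vu_{j-2}b$ is unimodular. Either $p$ sees it, or $s$ lies between them. In the latter case we move $s$ along this segment so that $s-p$ generates $\lat{p,s,u_{j-2}}$. In both cases $p$ sees $b$ and a point of odd height. So $p$ can be moved to $t$, within $vbs$ if $s\in[b,c]$, and within $vbc$ otherwise.

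Suppose now that $j=1$. Use new coordinates in which $v=(0,0)$, $u_m=(m,1)$ for $1\le m\le r$, $b=(1,2)$ and $c=(2r+1,2)$, where $r\ge2$. The polygon $\Delta_i$ has a vertex $c'=(x',y')$ with $y'\ge3$ and $y'\le2x'\le(2r+1)y'$. If $x'\ge y'$, the cell $\conv\{v,t,c',c\}$ contains $\tau$ and the hole $(2r,2)\in Q$, and we move $s$ there. If $x'<y'$, move $s$ to $u_2$. Then move $t$ to $(2,2)$ within $\conv\{v,b,c',u_2\}$, and finally move $s$ to $(1,1)$ within $vbc$. In each of these moves $\Lambda=M$.

\smallskip
By Steps 1--3, $V$ contains $T\cup s_0$. This proves uniqueness, and shows that the primitive component contains \emph{every} $g$-element subset of $I$.

\subsection{Kites}\label{sec:kites}
Let $\Delta$ be as in \eqref{eq:kite}, and put $e:=(0,1)$. The curves have equations $z^j(a_+w+a_-w^{-1})+p(z)=0$. The double cover $z$ has $2g+2$ ramification points, and at each of them $w\sqrt{a_+/a_-}=\pm1$. Let $r_\pm$ be the numbers of points of each sign, and put $\kappa:=(r_+-r_-)/2$. The sign of $\kappa$ depends on the square root, and $|\kappa|$ is the signature of \cite{LT23}; compare also \cite{BG}. Two ramification points have the same sign exactly when $w$ has even winding number along the cycle over an arc joining them.

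A set $S$ divides the axis $[0,h]$ into $g+1$ \emph{gaps}. The vanishing cycle of a gap lies over an arc joining two ramification points. These have equal signs if and only if the gap is even; this gives each even gap a sign. Adding $e$ to $\varphi(s)$ does not affect the equations \eqref{eq:log} for the function $z$, and changes the winding number of $w$ on $\beta_s$ by one. So it reverses the relative sign of any two even gaps separated by $s$.

Let $V$ be primitive and $g\ge2$. By Lemma~\ref{lem:drop}, $V$ contains a set with a gap of length $1$. Among such sets choose one with the largest number of odd gaps. By Lemma~\ref{lem:move}, adjacent gaps can be exchanged. If two adjacent even gaps had opposite signs, then the lattice $\Lambda$ of the point between them would contain an odd multiple of $e$. We could then replace them by two odd gaps. All other exchanges preserve the signs of the even gaps. Hence all even gaps have the same sign, and there are $|\kappa|$ of them.

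Given consecutive gaps $1,d,d'$, Lemma~\ref{lem:hidden} allows us to move the point between $d$ and $d'$ by multiples of $2e$. We therefore reach the sequence consisting of $g+1-|\kappa|\ge1$ ones followed by $|\kappa|$ twos, with the last gap increased by an even number. Such a sequence with sum $h$ exists exactly when \eqref{eq:kappa} holds.

For this set, \eqref{eq:twist} reduces $\varphi$ to a function $S\to\ZZ e/2\ZZ e$, defined modulo the vectors $e(\delta_x-\delta_y)$ of the odd gaps $[x,y]$. These classes correspond bijectively to the choices of relative signs of the even gaps. So exactly one branch has all signs equal, and it is primitive. This completes the proof of Proposition~\ref{prop:free}.

\subsection{The boundary map}
The ordered boundary points of a curve satisfy one multiplicative relation, by Weil reciprocity. They form a point of a variety $\BB$ isomorphic to a torus of dimension $n-1$. Let $J$ be the set of the $k$ labels assigned to $q$, and let $\BB\to\BB_J\cong(\CC^*)^k$ be the projection. From now on, $V$ denotes the normalized variety of maps $f$ belonging to a component. It has dimension $n+g-1$ and maps to $\BB$.

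\begin{proposition}\label{prop:stein}
The map $V\to\BB_J$ is dominant. The number of irreducible components of its general fibre is the index of the image of $\pi_1(V)$ in $H_1(\BB_J,\ZZ)$.
\end{proposition}

\begin{proof}
Normalize the coefficient of the equation at one vertex of $\Delta$. A curve with ordered boundary points is then a point of $\BB\times\CC^I$. The closure $R$ of the family of rational curves is finite over $\BB$. Indeed, consider an arc in this family whose boundary points converge. All legs of its tropicalization lie on lines through the origin. The moments of the edges about the origin form a flow on a tree that vanishes on the legs, so they all vanish. Thus the tropical curve is a fan, and the coefficients stay bounded. As $\dim R=n-1$, the map $R\to\BB$ is onto. The closure of $V$ contains $R$, which proves dominance.

Let $Z$ be the normalization of $\BB_J$ in $\CC(V)$. The general fibre of $V\to Z$ is irreducible, so $\pi_1(V)\to\pi_1(Z)$ is onto. It suffices to show that $Z\to\BB_J$ is \'etale. By purity of the branch locus, we may check this at a general point of a prime divisor $D\subset Z$.

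Let $\widetilde V$ be the normalization of the closure of $V$ in $\BB\times\CC^I$. The part of $R$ over a section of $\BB\to\BB_J$ gives a subvariety of $\widetilde V$ that is finite and surjective over $\BB_J$. Hence $\widetilde V\to Z$ is onto, and some prime divisor $E\subset\widetilde V$ dominates $D$. A general curve $C$ of $E$ has Newton polygon $\Delta$. It moves in a family of dimension $n+g-2$, and in a family of dimension $n+g-1-k>0$ when the points labelled by $J$ are fixed.

We claim that the limit stable map $f\colon C'\to X$ is unramified. A component of $C$ of genus $g_i$ with $n_i$ branches at the boundary moves in at most $n_i+g_i-1$ dimensions, and $\sum g_i\le g$. So $C$ is reduced and has at most two components. If it has two, their genera add up to $g$, and they are general in their Severi varieties and move independently. Then $C$ is nodal, and $C'$ is a partial normalization. If $C$ is irreducible, it has genus $g$: otherwise it would be general in a Severi variety of genus $g-1$, and these dominate $\BB$. So $C'$ is its normalization.

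In the last case, let $\mathfrak b$ be the reduced preimage of the boundary. The first-order deformations of the image give sections of $K_{C'}(\mathfrak b)$ that vanish at the ramification points in $\TT$. If $\deg\mathfrak b=n-1$, then $n\ge4$, and all sections occur. The bundle is very ample, which rules out ramification both in $\TT$ and at the point of tangency. If $\deg\mathfrak b=n$, let $\mathfrak b'$ consist of the $n-k$ unassigned points. Then all sections of $K_{C'}(\mathfrak b')$ occur. They have no common zero outside $\mathfrak b'$, because $n-k\ge2$ or $g\ge1$. This proves the claim.

The normal sheaf of $f$ is therefore $N=\omega_{C'}(f^*\partial X)$. We have $H^1(N)=0$, and the restriction of $H^0(N)$ to $f^*\partial X$ has corank $h^1(\omega_{C'})=1$. So the space of stable maps with ordered boundary points is smooth over $\BB$ at $f$, and hence over $\BB_J$. Near $f$ it is irreducible, it contains a dense subset of points of $V$, and its map to $\BB_J$ factors through $Z$. Thus $Z\to\BB_J$ is unramified along $D$.
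\end{proof}

\subsection{Loops}
Let $H\subseteq H_1(\BB,\ZZ)$ be the image of $\pi_1(V)$. We identify $H_1(\BB,\ZZ)$ with the group of functions $F\colon B\to\ZZ$ modulo constants: the differences of $F$ along the boundary segments are the winding numbers of the boundary points. Let $1_v$ be the characteristic function of $v\in B$.

\begin{proposition}\label{prop:loops}
Let $V$ be primitive. Then $H=H_1(\BB,\ZZ)$, unless $\Delta$ is a kite and $\kappa\ne0$. In that case $H$ consists of the functions with $F(1,j)\equiv F(-1,j)\pmod 2$.
\end{proposition}

\begin{proof}
Let $g=0$, so that $f$ is a translate of $\prod(z-z_i)^{\nu_i}$. When $z_i$ goes around $z_j$, the $i$-th and $j$-th boundary points wind $\pm\det(\nu_i,\nu_j)$ times, with opposite signs. Modulo any prime, the $\nu_i$ are non-zero and not all parallel. So the pairs with non-zero determinant form a connected graph, and these loops generate $H_1(\BB,\ZZ)$. For a kite, $\lat B=M$ forces $h$ to be odd, and then $\kappa=0$.

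Let $g\ge1$. Suppose that $V$ contains $S$, and that $F$ is affine on the triangles of a regular triangulation with vertex set $B\cup S$. Assume that its gradients are integral, and that their jump across each edge is divisible by the length of that edge. Then $F$ defines an integral vector in the span of the cone, together with a cocharacter of $\TT$. Rotating the $t_e$ and translating accordingly gives a loop in $V$. Its class is $F|_B$, since the boundary points are units times the monomials prescribed by the tropical curve. In particular, $H$ contains the linear functions.

Assume that $\Delta$ is not a kite, so that $S$ can be chosen freely. Fix a prime $\ell$ and a point $v\in B$ with neighbours $b,c$. We look for $S$ and a convex chain $b=w_0,w_1,\dots,w_m=c$ with inner points in $S$, such that the triangles $vw_iw_{i+1}$ have areas prime to $\ell$ and have no further points of $S$ on their sides. Consider the function that equals $1$ at $v$, is affine on these triangles, and vanishes elsewhere. A multiple of it prime to $\ell$ defines a loop, so $1_v\in H$ modulo $\ell$.

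If $v$ is not a vertex, take one inner point, at height one over its side. Let $v$ be a vertex with sail $u_1,\dots,u_r$. If $g\ge r$, take the whole sail. So let $g<r$.

Suppose that the sail is not contained in $[b,c]$, and take $S$ inside the sail. If the area of $vbc$ is prime to $\ell$, use the chain $b,c$. Otherwise $b-v$ and $c-v$ are parallel modulo $\ell$. Then both chains $b,u_1,c$ and $b,u_r,c$ give areas prime to $\ell$, and at least one of them has no other point of the sail on it.

Suppose that the sail lies on $[b,c]$. For odd $\ell$, divide $[b,c]$ into $g+1$ parts of lengths prime to $\ell$; all but two can be taken equal to $1$. For $\ell=2$, divide it into $g+1$ or $g$ odd parts, according to parity. In the second case, put the remaining point of $S$ off $[b,c]$.

This construction fails only if $\ell=2$ and $I\subset[b,c]$. Then $v$ is the only point of $B$ on its side of the line $bc$, so there are at most two exceptional points $v,v'$. A non-zero character modulo $2$ that kills $H$ must thus be $F\mapsto F(v)+F(v')$. It kills the linear functions, so $v\equiv v'$ modulo $2M$, and $\Delta$ is a kite. This proves the proposition for polygons that are not kites.

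For a kite, $V$ contains a set whose first gap is $1$, and a set whose last gap is $1$. So $H$ contains $1_{(0,0)}$, $1_{(0,h)}$ and the linear functions. These generate the stated subgroup of index two. If $\kappa=0$, then $V$ contains a set with all gaps odd, which gives an odd multiple of $1_{(1,j)}$. If $\kappa\ne0$, the condition $\kappa>0$ singles out a square root of $a_+/a_-$ on $V$. So $a_+/a_-$ has even winding number along every loop.
\end{proof}

\subsection{End of the proof}
Every component of $V_g(q)$ has dimension at least $n+g-1-k$, since it is cut out of $V_g(\emptyset)$ by $k$ hyperplanes. As $q$ is general, its dimension is exactly this number, and its general curve is nodal and transverse to the boundary. So it comes from a component of a general fibre of $V\to\BB_J$, for some $V$. The preimage of $R$ in $\widetilde V$ dominates $Z$. Hence the closure of this component contains general, and therefore nodal, rational curves.

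Let $V$ have lattice $L$ of index $m$. Then $V$ is the quotient of a primitive component for $(\Delta,L)$ by the deck group, which has order $m$. The $\nu_i$ are primitive in both lattices. So each point of $q$ has $m$ preimages, permuted freely by the deck group. Thus the fibre of $V$ over $q$ has $m^{\max\{k-1,0\}}$ times as many components as a general fibre of the primitive component.

By Propositions~\ref{prop:stein} and~\ref{prop:loops}, the latter fibre is irreducible, with one exception. It has two components if $\Delta$ is a kite for $L$, $\kappa\neq0$, and the character $F(1,j)+F(-1,j)$ modulo $2$ factors through $H_1(\BB_J,\ZZ)$. This character is the sum of the winding numbers of the two lower points, and also of the two upper points. So it factors exactly when $J$ contains one of these pairs, and then the two components differ by the sign of $\kappa$.

The lattice, the lift of $q$ and the signature do not depend on the order of the unassigned points. Hence all these components remain distinct in $|\CL|$. Summing over the components listed in Proposition~\ref{prop:free}, or taking $Y_0=\CM_{0,n}$ when $g=0$, proves the theorem. \qed

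\section{Final remarks}

\subsection{Tyomkin's example}
The polygon of \cite{Tyo14} is the kite with $j=2$ and $h=4$. For $g=1$ there are two admissible lattices, of index one and two, and $c_L=1$ for both. With $k=0,1,2,3$ assigned points, the Severi variety has $2,2,3,5$ components, respectively.

\subsection{The bounds of Lang and Tyomkin}
For $k=0$, Theorem~\ref{thm:main} shows that the general lower bound of \cite{LT23} is exact whenever $\Delta$ is not a kite for any admissible lattice. Their bound for kites counts each sublattice of even index once, and it can be exceeded. For instance, take $j=0$, $h=10$ and $g=2$. The sublattice of index two gives the kite with $h=5$, and contributes two components.

\subsection{Special points}
The assumption that $q$ is general cannot be removed, even on $\mathbb P^1\times\mathbb P^1$. Let $\Delta=[-1,1]\times[0,h]$ with $h\ge3$, and let $g=h-2$. Consider the curves $a(z)(w+w^{-1})+p(z)=0$, where $a$ and the two extreme coefficients of $p$ are fixed and general. They all have the same boundary points, and these points are distinct. Such a curve acquires a node when $p-2a$ or $p+2a$ has a double root. This gives two components, whereas for general boundary points there is only one. We do not determine all special positions at which the number of components changes, and we do not treat positive characteristic.

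\end{document}
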